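\documentclass[journal,onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amsthm,amssymb,cite}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mA}{\bs A}
\newcommand{\mU}{\bs U}
\newcommand{\va}{\bs a}
\newcommand{\vb}{\bs b}
\newcommand{\vd}{\bs d}
\newcommand{\ve}{\bs e}
\newcommand{\vf}{\bs f}
\newcommand{\vg}{\bs g}
\newcommand{\vu}{\bs u}
\newcommand{\vv}{\bs v}
\newcommand{\vw}{\bs w}
\newcommand{\vx}{\bs x}
\newcommand{\vy}{\bs y}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
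\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\argmin}{argmin}

\begin{document}

\title{Perfect Strangers: Compressed Sensing with an\\ Unknown Matrix and Arbitrary Supports}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study compressed sensing when the decoder does not know the $m\times n$ matrix $\mA$ and sees only observations $\mA\vx$ of unknown sparse signals. Earlier polynomial-time methods for finding $\mA$ require supports which are random, weakly correlated, or random for part of the data. We show that no such assumption is needed. Let the nonzero entries be drawn independently from a fixed symmetric law which is bounded, bounded away from zero, and takes more than two values. If the restricted isometry constant of $\mA$ is small, then every column that is used often enough can be found in polynomial time, whatever the distribution of the supports. For matrices with optimal isometry constants the sparsity may be $m^{1-\alpha}$ when $n$ is polynomial in $m$, and proportional to $m$ when $n$ is. This answers a question of Awasthi and Vijayaraghavan. When all columns are used, $\mA$ is found to any accuracy, so the multiplicative noise in Basis Pursuit can be made as small as desired.
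\end{abstract}

%=================================================================
\section{Introduction}
%=================================================================
Compressed sensing (CS) recovers a sparse signal $\vx\in\R^n$ from a short observation
\begin{equation}\label{eq:obs}
\vb=\mA\vx,
\end{equation}
where $\mA\in\R^{m\times n}$ and $m\le n$. The classical theory takes $\mA$ to be known. Herman and Strohmer~\cite{HS} examined the situation in which the decoder holds only $\hat{\mA}=\mA+\bs E$. They proved that Basis Pursuit (BP) remains stable when $\bs E$ is small on sparse vectors, with an error proportional to the size of $\bs E$ times the size of $\vb$. This \emph{multiplicative} noise cannot be reduced by making the signal stronger, and the guarantee is lost when $\bs E$ is large.

A sensor, however, is used many times. One may therefore ask whether $\mA$ can be computed from the observations themselves, without knowing the signals that produced them. When $\bs E$ has a special form, such as unknown gains, this is called self-calibration~\cite{LS}. We treat the extreme case in which no approximation to $\mA$ is available, which is known as \emph{dictionary learning}.

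Efficient methods for this problem rely on statistical assumptions about the \emph{supports} of the signals. Such assumptions are foreign to CS, whose guarantees hold for every support. They also fail for natural signals: radar targets come in clusters, wavelet coefficients come in trees, and some coordinates are used far more often than others. Awasthi and Vijayaraghavan~\cite{AV} asked whether a dictionary can be learned efficiently when the supports are arbitrary. We show that it can, and at sparsity levels far beyond $\sqrt m$.

Our model is described next. Section~\ref{sec:main} reviews earlier work and states the theorems, and Section~\ref{sec:proofs} proves them. Section~\ref{sec:BP} compares BP with the learned matrix to BP with the true one, and Section~\ref{sec:concl} concludes. The Appendix discusses Gaussian and two-valued entries.

\subsection{Assumptions and Notation}
Vectors and matrices are real and are set in boldface. We write $\norm{\cdot}$ for the Euclidean and spectral norms, and $\norm{\cdot}_F$ for the Frobenius norm. The matrix $\mA$ has unit columns $\va_1,\dots,\va_n$, where $n\ge2$, and $\mA_T$ is the submatrix with columns in $T$. Fix $1\le K\le n$. The \emph{restricted isometry constant} (RIC) is
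\[
\delta_{2K}=\max_{|T|\le 2K}\norm{\mA_T^\top\mA_T-\bs I}.
\]

Let $B\ge1$. A random signal $\vx$ with support $S$ is \emph{admissible} if $|S|\le K$, if $1\le|x_j|\le B$ for $j\in S$, and if, given the magnitudes $|x_j|$, the signs are independent and uniform. The support and the magnitudes may have any joint distribution. Put $p_j=\PP(j\in S)$.

Let $\mu$ be a symmetric probability measure on $\R$. Denote its support by $\Gamma$, and assume that the smallest and largest magnitudes in $\Gamma$ are $1$ and $B$. An admissible signal is \emph{$\mu$-valued} if, given $S$, its entries on $S$ are independent with law $\mu$. The distribution of $S$ remains arbitrary.

An algorithm receives independent copies of $\hat{\vb}=\mA\vx+\ve$, where the noise $\ve$ may depend on $\vx$. It is told $n$, $K$, $B$ and a frequency threshold $p$, and in the $\mu$-valued case it may depend on $\mu$. It is told nothing else about $\mA$ or the supports. We count arithmetic operations and, as is customary, treat eigendecompositions and bounded convex programs of polynomial size as solved exactly in polynomial time.

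%=================================================================
\section{Learning the Measurement Matrix}\label{sec:main}
%=================================================================
\subsection{Previous Work}
For square matrices and independent entries, efficient recovery was obtained for $K=O(\sqrt m)$ in~\cite{SWW} and for $K$ proportional to $m$ in~\cite{SQW}. Incoherent matrices with $n>m$ were treated in~\cite{AAJN,AGM,AGMM}, for nearly independent supports and $K$ below $\sqrt m$. Larger $K$ is possible when the entries are fully independent, through independent component analysis~\cite{GVX}, or when both the matrix and the supports are random~\cite{NW}.

Barak, Kelner and Steurer~\cite{BKS} brought the sum-of-squares method to this problem, and Ma, Shi and Steurer~\cite{MSS} made it run in polynomial time when $K$ and $n$ are proportional to $m$. These results allow some dependence, but the coordinates must have equal high moments and small mixed moments. The exponent of the running time grows with $n/m$ and with the accuracy.

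The closest work is~\cite{AV}. It gives a polynomial-time algorithm for $K$ up to about $\sqrt m$ when arbitrary supports are mixed with some uniformly random ones. It also proves that for $\pm1$ entries and $K$ up to $m/\mathrm{polylog}\,m$, polynomially many observations determine $\mA$, provided that every three indices appear together with inverse-polynomial probability. That second result uses an exponential search.

\subsection{Allowing arbitrary supports}
Fix an integer $r\ge2$. Our only assumption on the matrix is that, for a threshold $0<p\le K/n$,
\begin{equation}\label{eq:RIC}
\delta_{2K}\;\le\;\delta:=c_0\,p^{1/r}.
\end{equation}
Call column $\va_j$ \emph{frequent} if $p_j\ge p$. For an accuracy $\eps\in(0,1)$, call a randomized algorithm \emph{efficient} if it uses at most $(n/p\eps)^{C_*}$ observations and operations, and succeeds with probability at least $0.99$ whenever $\norm{\ve}\le(p\eps/n)^{C_*}$.

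\begin{thm}[A list containing the columns]\label{thm:list}
There are $c_0,C_*>0$, depending only on $r$ and $B$, with the following property. Assume~\eqref{eq:RIC}, let $\vx$ be admissible, and let $\eps\ge e^{-1/\delta}$. Then an efficient algorithm returns a list of unit vectors such that every frequent column lies within $\eps$ of a member of the list.
\end{thm}

\begin{thm}[Recovery of the matrix]\label{thm:main}
Fix $\mu$ with $B>1$. There are $c_0,C_*>0$, depending only on $r$ and $\mu$, with the following property. Assume~\eqref{eq:RIC} and let $\vx$ be $\mu$-valued.
\begin{enumerate}
\item[(i)] For $\eps\ge e^{-1/\delta}$, an efficient algorithm returns vectors which lie, up to sign, within $\eps$ of distinct columns of $\mA$. Every frequent column is among these columns.
\item[(ii)] If all columns are frequent, then for every $\eps\in(0,1)$ an efficient algorithm returns a matrix $\hat{\mA}$ with
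\[
\norm{\hat{\mA}-\mA\bs\Pi}_F\le\eps
\]
for some signed permutation matrix $\bs\Pi$.
\end{enumerate}
\end{thm}

\begin{rem}
Neither theorem restricts the correlations within a support. Two columns may always occur together, the support may be one of a few fixed blocks, and some columns may occur in every signal while others are rare.
\end{rem}

\begin{rem}
Theorem~\ref{thm:main} is false for $B=1$, since different matrices can then produce identically distributed observations. For the same reason the list in Theorem~\ref{thm:list} cannot in general be pruned to the true columns. The Appendix gives the example, and extends Theorem~\ref{thm:main} to $B=1$ under a condition on the supports which is weaker than the triple condition of~\cite{AV}.
\end{rem}

To see what~\eqref{eq:RIC} permits, take any matrix with
\[
\delta_{2K}\le C\sqrt{K\log(en/K)/m}.
\]
A Gaussian matrix with normalized columns has this property with high probability~\cite{BDDW}. Let $p=(K/n)^s$ for a fixed $s\ge1$, and fix $\alpha>0$. If $r>2s(1+\alpha)/\alpha$, then~\eqref{eq:RIC} holds whenever
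\begin{equation}\label{eq:range}
K\le c\,m\,(m/n)^{\alpha}
\end{equation}
with a sufficiently small constant $c$. Thus for $n=O(m)$ the sparsity can be \emph{proportional to $m$}. For $n$ polynomial in $m$ it can be $m^{1-\alpha'}$ for any fixed $\alpha'>0$, and $p$ can then be any inverse polynomial. In both cases $\eps$ may be inverse polynomial in Theorem~\ref{thm:main}(ii), and the running time is polynomial in $n$.

\subsection{Outline of the method}
Earlier moment methods look for directions $\vw$ in which $\ip{\vb}{\vw}$ has \emph{large} high moments. With correlated supports these need not be columns. We use instead that $\ip{\vb}{\va_i}$ is essentially \emph{bounded}. A direction which draws its variance from many columns at once sees a nearly Gaussian sum, whose high moments grow too quickly. Upper bounds on moments define a convex set, and Lemma~\ref{lem:heavy} shows that every significant direction in this set is correlated with a single column. The proof treats one support at a time, so correlations within supports play no role. It also holds for a semidefinite relaxation of the set.

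The remaining steps adapt known ideas. We round the relaxation by a Gaussian contraction as in~\cite{MSS}, after a spectral truncation related to that of~\cite{SS}. An energy-decrement argument in the style of~\cite{FK} turns weak correlations into approximations. These are sharpened by thresholding and averaging, as in~\cite{AGM,Schnass}. False candidates are removed by a test modeled on the one in~\cite{AV}, and the final step uses iterative hard thresholding~\cite{BD}.

%=================================================================
\section{Proofs}\label{sec:proofs}
%=================================================================
\subsection{Conventions and elementary bounds}
The letters $C,c$ denote positive constants which depend only on $r$ and $B$, and on $\mu$ in the proof of Theorem~\ref{thm:main}. They do not depend on $c_0$, which is chosen afterwards. Since $1/p\le\delta^{-r}$ and $\delta\le c_0$, each of the finitely many expressions of the following form that we meet satisfies
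\begin{equation}\label{eq:negl}
C(p\delta)^{-C}e^{-c/\delta^2}\le e^{-1/\delta}\le\delta .
\end{equation}

Except in the very last step, the data enter only through polynomially many expectations of functions of $\vb$. On a ball containing all observations, these functions and their Lipschitz constants are bounded by a polynomial in $n$. We estimate each expectation by an average over fresh observations. By Hoeffding's inequality and a union bound, we may assume that every estimate has Euclidean error at most $\nu$, where $\nu$ is as large a fixed power of $p\eps/n$ as we wish. This power, and then $C_*$, are chosen last.

The RIC gives $\norm{\mA_T}^2\le1+\delta\le2$ for $|T|\le2K$, and
\begin{equation}\label{eq:cross}
\sum_{j\in T\setminus\{i\}}\ip{\va_i}{\va_j}^2\le\delta^2\qquad(|T|\le K).
\end{equation}
Splitting the indices into at most $2/p$ blocks of size at most $K$, we get
\begin{equation}\label{eq:global}
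\norm{\mA}^2\le 4/p,\qquad \sum_{j\ne i}|\ip{\va_i}{\va_j}|^l\le 2\delta^l/p\le1\quad(l\ge r).
\end{equation}

Write $\E_\pm$ and $\PP_\pm$ for averages over the signs of $\vx$ with the magnitudes fixed. A linear combination of independent signs with variance $\sigma^2$ exceeds $t$ in magnitude with probability at most $2e^{-t^2/2\sigma^2}$. The conditional variance of $\ip{\vb}{\vw}$ is
\[
W(\vw)=\sum_jt_j\le2B^2\norm{\vw}^2,\qquad t_j=x_j^2\ip{\va_j}{\vw}^2 .
\]
Expanding in multi-indices $\bs\alpha$ gives
\begin{equation}\label{eq:khin}
W^k=\sum_{|\bs\alpha|=k}\frac{k!}{\bs\alpha!}\,\bs t^{\bs\alpha},\qquad
\E_\pm\ip{\vb}{\vw}^{2k}=\sum_{|\bs\alpha|=k}\frac{(2k-1)!!}{\prod_j(2\alpha_j-1)!!}\cdot\frac{k!}{\bs\alpha!}\,\bs t^{\bs\alpha}.
\end{equation}
The extra factor in the second sum lies between $1$ and $(2k-1)!!$. It equals $(2k-1)!!$ when no index is repeated.

\subsection{A convex set containing the columns}
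Fix a tolerance $\tau\in(0,1)$ and an integer $R\ge4r$, both to be chosen below. Let $q\in[p,1]$ be a power of two. Put $P_k(\vw)=\E\ip{\vb}{\vw}^{2k}$, let $\hat P_k$ be its empirical version, and assume that the moment tensors for $k\le R$ have error $\nu\le\tau p$. Define the symmetric convex set
\begin{equation}\label{eq:body}
\mathcal K=\bigl\{\vw:\ \norm{\vw}^2\le1,\quad \hat P_r(\vw)\le(3B)^{2r}q,\quad \hat P_R(\vw)\le(3B)^{2R}q\bigr\}.
\end{equation}
It contains every column with $p_i\le q$. Indeed, $\ip{\vb}{\va_i}-x_i$ has conditional variance at most $B^2\delta^2$ by~\eqref{eq:cross}. Hence, if $c_0\le1/2R$ and $r\le k\le R$,
\[
P_k(\va_i)\le2^{2k-1}B^{2k}\bigl(q+(2k\delta^2)^k\bigr)\le(2B)^{2k}q .
\]

We use the standard sum-of-squares relaxation; see~\cite{BKS,MSS}. Given polynomial constraints $f_l(\vw)\ge0$, write $F\preceq G$ if $G-F=\sigma_0+\sum_l\sigma_lf_l$, where the $\sigma_l$ are sums of squares and every term has degree at most $2R$. A \emph{pseudo-expectation} is a linear functional $\pE$ on polynomials of degree at most $2R$ which is monotone for $\preceq$ and has $\pE1=1$. Evaluation at a feasible point is an example. Finding a pseudo-expectation which satisfies a further linear inequality is a semidefinite program of polynomial size.

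Our constraints always include those of~\eqref{eq:body}. Within the degree bound, the following rules hold.
\begin{enumerate}
\item[(a)] A relation $F\preceq G$ may be multiplied by a sum of squares. Also $(\pE FG)^2\le\pE F^2\,\pE G^2$.
\item[(b)] For a symmetric matrix $\bs M$ we have $\pm\ip{\vw^{\otimes k}}{\bs M\vw^{\otimes k}}\preceq\norm{\bs M}\,\norm{\vw}^{2k}\preceq\norm{\bs M}$.
\item[(c)] If $F^2\preceq a^2$ and $G^2\preceq b^2$ with $a,b>0$, then $\pm FG\preceq ab$. This follows by expanding $(bF\mp aG)^2$.
\item[(d)] If $F$ is a sum of squares, $0<\eta\le1$ and $s\ge1$, then $F\preceq\eta+\eta^{-s}F^s$. Indeed, $\eta+\eta^{-s}t^s-t$ is nonnegative for $t\ge0$, so it equals $\sigma_0(t)+t\sigma_1(t)$ with both terms of degree at most $s$.
\end{enumerate}
All certificates below have degree at most $\max(2R,8r)=2R$. By~\eqref{eq:global} and Gershgorin's theorem, the Gram matrix of the tensors $\va_j^{\otimes l}$ has norm at most $2$. Rule (b) therefore gives
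\begin{equation}\label{eq:bessel}
\sum_j\ip{\va_j}{\vw}^{2l}\preceq2\qquad(r\le l\le R).
\end{equation}

\begin{lem}[A heavy coordinate]\label{lem:heavy}
There are $R\ge4r$ and $\beta\in(0,1)$, depending only on $r$, $B$ and $\tau$, such that every pseudo-expectation with $\pE\hat P_{r+1}\ge2\tau q$ satisfies
\[
\pE\sum_j\ip{\va_j}{\vw}^{6r}\ge\beta .
\]
\end{lem}

\begin{proof}
Put $M=16B^2$. Every monomial in the $t_j$ is a square. Thus~\eqref{eq:khin}, \eqref{eq:body} and rule (b) give
\[
W\preceq M,\qquad \E W^k\preceq P_k\preceq M^kq\quad(k=r,R),\qquad
\pE\,\E W^{r+1}\ge\tau'q,
\]
where $\tau'=\tau/(2r+1)!!$. Let $\eta=\tau'/(3M^r)$. By rule (d), $W^{r+1}\preceq\eta W^r+\eta^{-R}W^R$, and so
\begin{equation}\label{eq:WR}
\pE\,\E W^R\ge\eta^R(\tau'-\eta M^r)q\ge2\eta^{R+1}q .
\end{equation}
Now separate the terms of $W^R$ with distinct indices from those with a repeated index. Since $(2R-1)!!\ge R!$, formula~\eqref{eq:khin} yields
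\[
W^R\preceq\frac1{R!}\,\E_\pm\ip{\vb}{\vw}^{2R}+R^2\,W^{R-2}\sum_jt_j^2 .
\]
As $\eta$ does not depend on $R$, we can choose $R$ so that $M^R/R!\le\eta^{R+1}$. The first term on the right then accounts for at most $\eta^{R+1}q$ in~\eqref{eq:WR}. Using $W^{R-2}\preceq M^RW^r$ in the second term, we obtain
\[
\pE\,\E\Bigl[W^r\sum_jt_j^2\Bigr]\ge2\eta_1q,\qquad \eta_1=\frac{\eta^{R+1}}{2R^2M^R}.
\]
Let $\lambda=\eta_1/M^{r+1}$ and $Q=\sum_j\ip{\va_j}{\vw}^{6r}$. Rule (d) gives $t_j^2\preceq\lambda t_j+\lambda^{-3r}t_j^{3r}$, hence
\[
\sum_jt_j^2\preceq\lambda M+\lambda^{-3r}B^{6r}Q.
\]
The polynomial $Q$ is a sum of squares and does not depend on $\vx$, so $Q\,\E W^r\preceq M^rq\,Q$. It follows that
\[
2\eta_1q\le\eta_1q+\lambda^{-3r}B^{6r}M^rq\;\pE Q .
\]
Canceling $q$ proves the lemma.
\end{proof}

\subsection{Rounding the relaxation}
We need the following bound for Gaussian matrix series~\cite[Thm.~4.1]{Tropp}. If $\bs M_l$ are symmetric $N\times N$ matrices with $\norm{\sum_l\bs M_l^2}\le1$, and $g_l$ are independent standard Gaussians, then
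\begin{equation}\label{eq:tropp}
\PP\Bigl(\Bigl\Vert\sum_lg_l\bs M_l\Bigr\Vert\ge t\Bigr)\le2Ne^{-t^2/2}.
\end{equation}
Let $\bs\Phi=\vw^{\otimes2r}$, regarded as a vector of $N=m^{2r}$ polynomials. Note that $\norm{\bs\Phi}^2\preceq1$.

\begin{lem}[Rounding]\label{lem:round}
For every $\beta_1\in(0,1)$ there are $\kappa>0$ and a randomized polynomial-time procedure which takes $\pE$ and returns a list of unit vectors in $\R^N$ with the following property. Suppose that $\norm{\vf}\le1$ and that $X=\ip{\vf}{\bs\Phi}$ obeys
\begin{equation}\label{eq:third}
\pE X^3\ge\beta_1\bigl(\pE X^2+1/n\bigr).
\end{equation}
Then, with probability at least $1/2$, the list contains a vector $\vy$ with $|\ip{\vy}{\vf}|\ge\kappa$.
\end{lem}

\begin{proof}
Let $\rho=\pE X^2$ and $D=36/\beta_1^2$. Since $X^2\preceq1$ and $X\preceq1$, we have $\beta_1/n\le\rho\le1$. By trying all powers of two in the relevant range, we may assume that we hold a number $\vartheta\in[D\rho,2D\rho]$. Let $\bs P$ be the projection onto the eigenvectors of $\pE\bs\Phi\bs\Phi^\top$ with eigenvalues at most $\vartheta$. Set
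\[
\bs\Psi=\bs P\bs\Phi,\qquad \mathcal T=\vartheta^{-1}\,\pE\,\bs\Psi^{\otimes3}.
\]
The procedure draws a standard Gaussian vector $\vg\in\R^N$ and outputs an orthonormal eigenbasis of the matrix $\mathcal T(\vg,\cdot,\cdot)$. It does this polynomially many times.

We first check that the truncation preserves the third moment. Let $X'=\ip{\vf}{\bs\Psi}$. The definition of $\bs P$ gives $\pE X'^2\le\rho$ and $\norm{\vf-\bs P\vf}^2\le\rho/\vartheta\le1/D$. Hence $\pm(X-X')\preceq D^{-1/2}$. The polynomial $X^2+XX'+X'^2$ is a sum of squares with pseudo-expectation at most $3\rho$. Therefore
\[
\pE X'^3\ge\beta_1\rho-3\rho D^{-1/2}=\beta_1\rho/2,
\]
so $\mathcal T(\vf,\vf,\vf)\ge4\kappa_1$ with $\kappa_1=\beta_1/(16D)$.

Next, for any matrix $\bs Y$ we have $(\bs\Psi^\top\bs Y\bs\Psi)^2\preceq\norm{\bs\Psi}^2\norm{\bs Y\bs\Psi}^2\preceq\norm{\bs Y\bs\Psi}^2$, and $\pE\norm{\bs Y\bs\Psi}^2\le\vartheta\norm{\bs Y}_F^2$. Also $\pE\ip{\vy}{\bs\Psi}^2\le\vartheta\norm{\vy}^2$. The Cauchy--Schwarz inequality in rule (a) now gives
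\begin{equation}\label{eq:flat}
\norm{\mathcal T(\vy,\cdot,\cdot)}_F\le\norm{\vy}\qquad\text{for all }\vy .
\end{equation}
In particular $\norm{\vf}\ge\norm{\vf}^3\ge4\kappa_1$. Choose an orthonormal basis $\vf_1,\dots,\vf_N$ with $\vf_1=\vf/\norm{\vf}$, and put $\bs M_l=\mathcal T(\vf_l,\cdot,\cdot)$. By symmetry of $\mathcal T$ and~\eqref{eq:flat},
\[
\sum_l\norm{\bs M_l\vy}^2=\norm{\mathcal T(\vy,\cdot,\cdot)}_F^2\le\norm{\vy}^2.
\]
Let $g_l=\ip{\vg}{\vf_l}$ and $t=\sqrt{2\log4N}$. By~\eqref{eq:tropp}, $\norm{\sum_{l\ge2}g_l\bs M_l}\le t$ with probability at least $1/2$. Independently, $g_1\ge t/\kappa_1$ with probability at least $(4N)^{-C/\kappa_1^2}$. So after polynomially many trials, with probability at least $1/2$, both events occur in some trial.

In that trial $\bs Z=\mathcal T(\vg,\cdot,\cdot)/g_1$ satisfies $\norm{\bs Z-\bs M_1}\le\kappa_1$, and thus $\vf_1^\top\bs Z\vf_1\ge3\kappa_1$. Since $\norm{\bs M_1}_F\le1$, we have $\norm{\bs Z}\le2$, and at most $\kappa_1^{-2}$ eigenvalues of $\bs Z$ exceed $2\kappa_1$. One of the corresponding eigenvectors $\vy$ must have $\ip{\vy}{\vf_1}^2\ge\kappa_1^3/2$. The lemma follows with $\kappa=\kappa_1^3$.
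\end{proof}

\begin{prop}[A coarse list]\label{prop:coarse}
Fix $\tau\in(0,1)$, and let $c_0$ be small enough in terms of $r$, $B$ and $\tau$. In polynomial time, and with probability at least $0.999$, one can compute a list of vectors in the unit ball which contains, for each frequent column $\va_i$, a vector $\vu$ with
\begin{equation}\label{eq:coarse}
\E\,W(\vu-\va_i)^{r+1}\le6\cdot4^{r+1}\,\tau p_i .
\end{equation}
\end{prop}

\begin{proof}
We run the following for every $q$, and consider a frequent column with $q/2<p_i\le q$. Take $\beta$ from Lemma~\ref{lem:heavy}, and take $\kappa$ from Lemma~\ref{lem:round} with $\beta_1=\beta/8$. Put $J=\lceil\kappa^{-2}\rceil$ and $\gamma=\beta/(12J)$.

\emph{Step 1.} We build a polynomial-size set $\mathcal G$ of unit vectors in $\R^m$ such that
\begin{equation}\label{eq:witness}
\vw\in\mathcal K,\quad\hat P_{r+1}(\vw)\ge2\tau q
\quad\Longrightarrow\quad|\ip{\vg}{\vw}|>\gamma\ \text{ for some }\vg\in\mathcal G .
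\end{equation}
Start with $\mathcal G$ empty. In each round, look for a pseudo-expectation with $\pE\hat P_{r+1}\ge2\tau q$ under the constraints~\eqref{eq:body} and $\ip{\vg}{\vw}^2\le\gamma^2$ for $\vg\in\mathcal G$. If there is none, then~\eqref{eq:witness} holds and we stop. Otherwise run the procedure of Lemma~\ref{lem:round} polynomially many times, so that its failure probability is exponentially small. Reshape each output as an $m^{2r-1}\times m$ matrix, and add all of its right singular vectors to $\mathcal G$.

To bound the number of rounds we keep, for the analysis only, a residual $\vd_j$ for each $j$, starting from $\vd_j=\va_j$. An \emph{update} replaces $\vd_j$ by $\vd_j-\ip{\vd_j}{\vg}\vg$, where $\vg\in\mathcal G$ and $|\ip{\vd_j}{\vg}|\ge\kappa$. This lowers $\norm{\vd_j}^2$ by at least $\kappa^2$, so each residual is updated at most $J$ times. It suffices to show that every round which does not stop makes an update possible.

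The vector $\va_j-\vd_j$ is a combination of at most $J$ members of $\mathcal G$, with coefficients in $[-1,1]$. Hence $\ip{\va_j-\vd_j}{\vw}^2\preceq J^2\gamma^2$. Put
\[
v_j=\ip{\va_j}{\vw},\qquad v_j'=\ip{\vd_j}{\vw},\qquad
X_j=\ip{\va_j^{\otimes(2r-1)}\otimes\vd_j}{\bs\Phi}=v_j^{2r-1}v_j' .
\]
Then $X_j^2\preceq v_j^{4r-2}$, and rule (c) gives
\[
v_j^{6r}-X_j^3=v_j^{4r-2}\,(v_j-v_j')\,v_j^{2r-1}\bigl(v_j^2+v_jv_j'+v_j'^2\bigr)\preceq3J\gamma\,v_j^{4r-2}.
\]
Summing over $j$ and using~\eqref{eq:bessel} and Lemma~\ref{lem:heavy}, we find
\[
\sum_j\pE X_j^2\le2,\qquad\sum_j\pE X_j^3\ge\beta-6J\gamma=\beta/2 .
\]
So some $X_j$ satisfies~\eqref{eq:third}. For this $j$, Lemma~\ref{lem:round} supplies an output whose reshaped matrix $\bs Y$ has $\norm{\bs Y}_F=1$ and $\norm{\bs Y\vd_j}\ge\kappa$. Now $\norm{\bs Y\vd_j}^2$ is a weighted average of $\ip{\vg}{\vd_j}^2$ over the right singular vectors $\vg$ of $\bs Y$. One of them therefore permits an update. The process stops within $nJ+1$ rounds.

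\emph{Step 2.} Start from $\vu=\bs0$. A \emph{move} replaces $\vu$ by the Euclidean projection onto $\mathcal K$ of $\vu\pm2\gamma\vg$, for some sign and some $\vg\in\mathcal G$. List every vector that can be reached in at most $\gamma^{-2}$ moves. This list has polynomial size.

If $\vu\in\mathcal K$, then $\vw=(\va_i-\vu)/2\in\mathcal K$. If moreover $\hat P_{r+1}(\vw)\ge2\tau q$, then by~\eqref{eq:witness} some move lowers $\norm{\va_i-\vu}^2$ by at least $4\gamma^2$. Here we use that projecting onto $\mathcal K$ does not increase the distance to $\va_i\in\mathcal K$. The squared distance starts at $1$, so some listed vector has $\hat P_{r+1}(\vw)<2\tau q$. For this vector,
\[
\E\,W(\vu-\va_i)^{r+1}\le4^{r+1}P_{r+1}(\vw)\le4^{r+1}\cdot3\tau q,
\]
and $q<2p_i$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:list}}
Fix an odd, nondecreasing, piecewise polynomial function $h$ with Lipschitz derivative, such that $h=0$ on $[0,1/3]$ and $h=1$ on $[2/3,\infty)$. With $\sgn0=0$, we have
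\begin{equation}\label{eq:h}
|z-x_i|\le1/3\quad\Longrightarrow\quad h(z)=\sgn x_i\ \text{ and }\ h'(z)=0 .
\end{equation}
Let $\vu^+$ be the estimate of $\E[\vb\,h(\ip{\vb}{\vu})]$, normalized to unit length. (If the estimate is zero, take any unit vector.) Fix an index $i$, write $\vv=\mA^\top\vu$, and define
\[
\zeta=\sum_{j\ne i}x_jv_j,\qquad\pi(\vu)=\PP(|\zeta|>1/6),\qquad
\sigma_{\vx}(\vu)=\Bigl(\sum_{j\ne i}x_j^2v_j^2\Bigr)^{1/2}.
\]
The seminorm $\sigma_{\vx}$ obeys $\sigma_{\vx}(\vu)^2\le W(\vu)$ and $\sigma_{\vx}(\va_i)\le B\delta$.

\begin{lem}[One averaging step]\label{lem:step}
Let $\norm{\vu}\le1$, $|v_i-1|\le1/(6B)$, and $\pi(\vu)+\nu\le cp_i$. Then
\begin{equation}\label{eq:step1}
\norm{\vu^+-\va_i}\le C\bigl(\pi(\vu)+\nu\bigr)/p_i ,
\end{equation}
and for every possible value $\vx'$ of the signal,
\begin{equation}\label{eq:step2}
\sigma_{\vx'}(\vu^+)\le C\Bigl(\frac{\pi(\vu)}{p_i}\,\sigma_{\vx'}(\vu)+\delta+\frac{\nu}{p_i}\Bigr).
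\end{equation}
\end{lem}

\begin{proof}
Let $z=\ip{\vb}{\vu}=x_iv_i+\zeta$. By~\eqref{eq:h}, $h(z)=\sgn x_i$ whenever $|\zeta|\le1/6$. Hence
\[
\lambda:=\E[x_ih(z)]\ge p_i-2B\pi(\vu)\ge p_i/2.
\]
Put $\varphi_i=0$ and $\varphi_j=\E_\pm[x_jh(z)]$ for $j\ne i$, and let $\pi_\pm=\PP_\pm(|\zeta|>1/6)$. Reversing the sign of $x_j$, where $j\ne i$, moves $z$ by $2|x_jv_j|$. It leaves $h(z)$ unchanged unless $|\zeta|>1/6$ before or after the reversal. Pairing the two sign patterns gives
\begin{equation}\label{eq:phi}
|\varphi_j|\le C\pi_\pm\,x_j^2|v_j| .
\end{equation}
Thus $\bs\varphi$ is $K$-sparse and $\norm{\bs\varphi}\le C\pi_\pm$. Before normalization, our estimate is $\lambda(\va_i+\bs\Delta)$, where $\lambda\bs\Delta$ is within $\nu$ of $\E\mA\bs\varphi$. So $\norm{\bs\Delta}\le C(\pi(\vu)+\nu)/p_i\le1/2$, and~\eqref{eq:step1} follows from $\norm{\vu^+-\va_i}\le2\norm{\bs\Delta}$.

On the support of $\vx'$, the vectors $\mA^\top\mA\bs\varphi$ and $\bs\varphi$ differ in norm by at most $\delta\norm{\bs\varphi}$. Together with~\eqref{eq:phi}, this gives $\sigma_{\vx'}(\mA\bs\varphi)\le C\pi_\pm(\sigma_{\vx'}(\vu)+\delta)$. Average over the magnitudes of $\vx$ with $\vx'$ fixed, add the contributions of $\va_i$ and of the sampling error, and use $\norm{\va_i+\bs\Delta}\ge1/2$. This proves~\eqref{eq:step2}.
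\end{proof}

The algorithm iterates $\vu_{t+1}=\vu_t^+$ from every vector in the coarse list. Suppose that $\va_i$ is frequent and that $\vu_0$ satisfies~\eqref{eq:coarse}. Put $Y=W(\vu_0-\va_i)^{1/2}$, a function of $\vx$ bounded by $3B$. We claim that, for a constant $C'$ and all $t$,
\begin{equation}\label{eq:induct}
|\ip{\va_i}{\vu_t}-1|\le\frac1{6B},\qquad
\sigma_{\vx}(\vu_t)\le2^{-t}Y+C'\delta\quad\text{for all }\vx .
\end{equation}
For $t=0$ the second bound is the triangle inequality. The first holds for small $\tau$, because
\[
p_i|\ip{\va_i}{\vu_0}-1|^{2r+2}\le\E Y^{2r+2}\le C\tau p_i.
\]
If~\eqref{eq:induct} holds at time $t$, then Markov's inequality and~\eqref{eq:khin} give
\[
\pi(\vu_t)\le C\,\E\sigma_{\vx}(\vu_t)^{2r+2}\le C\tau p_i+C(C'\delta)^{2r+2}.
\]
Take $\nu\le p\delta$, and let $C'\ge B$ be at least four times the constant in~\eqref{eq:step2}. Choose $\tau$, and then $c_0$, so small that Lemma~\ref{lem:step} applies, the right side of~\eqref{eq:step1} is at most $1/(6B)$, and the coefficient of $\sigma_{\vx'}(\vu)$ in~\eqref{eq:step2} is at most $1/2$. This is possible since $\delta^{2r+2}\le c_0p_i$. Then~\eqref{eq:induct} holds at time $t+1$.

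After $t=\lceil\log_2(1/\delta)\rceil$ steps we have $\sigma_{\vx}(\vu_t)\le C\delta$ for all $\vx$, so $\pi(\vu_t)\le2e^{-c/\delta^2}$. By~\eqref{eq:step1} and~\eqref{eq:negl}, the next iterate lies within $\eps$ of $\va_i$. \hfill$\blacksquare$

\subsection{Proof of Theorem~\ref{thm:main}(i)}\label{sec:select}
For a true column, $\ip{\vb}{\va_i}$ almost always lies near $\Gamma_0=\Gamma\cup\{0\}$. We show that this property singles out the columns. Let $\xi_j$ be independent with law $\mu$, and put
\[
\theta_0=1/(60B),\qquad\theta=\theta_0^2/4.
\]

\begin{lem}\label{lem:rigid}
There is $\eta\in(0,1/100)$, depending only on $\mu$, such that every finite sum $Z=\sum_jv_j\xi_j$ has the following properties.
\begin{enumerate}
\item[(a)] If $\norm{\vv}\le\theta_0$, then $\PP(|Z|>1/6)\le\PP(1/20<|Z|\le1/6)$.
\item[(b)] Let $\theta_0\le\norm{\vv}\le2$ and $\PP(\dist(Z,\Gamma_0)\ge2\eta)\le\eta$. Then, up to order and signs, $\vv$ lies within $\theta$ of $(1,0,0,\dots)$, or else $B=1$ and $\vv$ lies within $\theta$ of $(\frac12,\frac12,0,\dots)$.
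\end{enumerate}
\end{lem}

\begin{proof}
(a) For sums of independent symmetric variables, the Hoffmann-J{\o}rgensen inequality~\cite[Prop.~6.7]{LT} states that
\[
\PP(|Z|>2t+s)\le4\,\PP(|Z|>t)^2+\PP\bigl(\max_j|v_j\xi_j|>s\bigr).
\]
Take $s=t=1/20$. The last term vanishes, and $\PP(|Z|>1/20)\le1/9$ by Chebyshev's inequality. Hence $\PP(|Z|>1/6)\le\frac12\PP(|Z|>1/20)$, which gives (a).

(b) Suppose there is a sequence of counterexamples with $\eta\to0$. Make the entries of each vector nonnegative and nonincreasing. Along a subsequence the norms converge, and the entries converge to those of some $\vv^*\in\ell_2$. By Lindeberg's theorem, the sums converge in law to $\sum_jv_j^*\xi_j$ plus an independent Gaussian of variance $(\lim\norm{\vv}^2-\norm{\vv^*}^2)\,\E\xi_1^2$. The limit law is carried by the compact set $\Gamma_0$, so this variance is zero. Thus $\vv\to\vv^*$ in $\ell_2$, and $\vv^*\ne\bs0$.

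With positive probability, any given finite set of the $\xi_j$ lies close to $B$ while the rest of the series is nonnegative. Since the limit is at most $B$, we get $\sum_jv_j^*\le1$. The series therefore converges uniformly, and
\[
\sum_jv_j^*s_j\in\Gamma_0\qquad\text{for all choices of }s_j\in\Gamma .
\]
In particular $v_1^*-v_2^*+v_3^*-\cdots$ lies in $\Gamma_0\cap[0,v_1^*]$, so it equals $1$ or $0$. In the first case $\vv^*=(1,0,\dots)$. In the second case $v_{2l-1}^*=v_{2l}^*$ for all $l$. Canceling all pairs but the first shows that $v_1^*(s+s')\in\Gamma_0$ for all $s,s'\in\Gamma$. Taking $s=s'=1$ gives $v_1^*\ge1/2$, so $\vv^*=(\frac12,\frac12,0,\dots)$.

In this second case the closed set $\Gamma\cap[1,B]$ contains the midpoint of any two of its points, so it equals $[1,B]$. If $B>1$, then $(s-1)/2\in\Gamma_0$ for $s$ slightly larger than $1$, which is impossible. Hence $\vv^*$ is one of the vectors allowed in (b), contradicting the choice of the sequence.
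\end{proof}

We may assume $\eps\le\delta$. Let $\omega=c_1\eps$ for a small constant $c_1$, and take $\nu\le\omega p$. Fix a Lipschitz function $\psi:\R\to[0,1]$ which is $0$ within distance $\eta$ of $\Gamma_0$ and $1$ at distance $2\eta$ or more. Apply Theorem~\ref{thm:list} with accuracy $\delta$. For each listed $\vu$ put $z=\ip{\vb}{\vu}$, and \emph{accept} $\vu$ if the estimate of $\E\psi(z)$ is at most $2\omega p$ and the estimate of $\E|h(z)|$ is at least $p/2$.

\emph{Step 1: good vectors are accepted.} If $\norm{\vu-\va_i}\le\delta$, then $z-x_i$ has conditional variance at most $9B^2\delta^2$. By~\eqref{eq:negl}, $\PP(|z-x_i|>\eta)\le\omega p$. So $\vu$ is accepted when $\va_i$ is frequent.

\emph{Step 2: an accepted vector is near a column.} If $\vu$ is accepted, then
\begin{equation}\label{eq:accept}
\E\psi(z)\le3\omega p,\qquad\PP(|z|>1/3)\ge\E|h(z)|\ge p/3 .
\end{equation}
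Let $\vv=\mA^\top\vu$. Call a support $S$ \emph{small} if $\norm{\vv_S}\le\theta_0$. Call it \emph{bad} if it is not small and $\E[\psi(z)\mid S]>\eta$, and \emph{regular} if it is neither small nor bad. By Lemma~\ref{lem:rigid}(a) and Markov's inequality,
\begin{equation}\label{eq:irreg}
\PP(|z|>1/3,\ S\text{ small})\le3\omega p,\qquad\PP(S\text{ bad})\le3\omega p/\eta .
\end{equation}
For small $c_1$, comparison with~\eqref{eq:accept} shows that a regular support exists. Since $B>1$, Lemma~\ref{lem:rigid}(b) gives an index $i$ with $|v_i|\ge1-\theta$.

\emph{Step 3: one more averaging step suffices.} By symmetry assume $v_i\ge1-\theta$. For every support,
\[
\norm{\vv_{S\setminus\{i\}}}^2\le1+\delta-(1-\theta)^2\le\theta_0^2.
\]
So Lemma~\ref{lem:rigid}(a) applies to $\zeta$, and gives
\[
\PP(|\zeta|>1/6\mid S)\le2\,\PP(-1/6\le\zeta<-1/20\mid S).
\]
Consider the event on the right. If $i\notin S$, then $\psi(z)=1$. If $i\in S$ and $x_i\in[1,1.01]$, then $0.8\le z\le0.96$, and again $\psi(z)=1$. Given $S$, the entry $x_i$ is independent of $\zeta$, and $\mu([1,1.01])>0$. Hence
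\[
\pi(\vu)\le C\,\E\psi(z)\le C\omega p.
\]
Also $p_i\ge\PP(|z|>1/3)-\pi(\vu)\ge p/4$. Now~\eqref{eq:step1} gives $\norm{\vu^+-\va_i}\le C\omega\le\eps$.

We output the vectors $\vu^+$ for accepted $\vu$, omitting any whose inner product with an earlier output exceeds $1/2$ in magnitude. Distinct columns have inner product at most $\delta$ in magnitude, so exactly one vector remains for each column found. \hfill$\blacksquare$

\subsection{Proof of Theorem~\ref{thm:main}(ii)}
Apply part (i) with accuracy $\delta$. After reordering the columns of $\mA$ and changing their signs, we hold a matrix $\mU$ with unit columns such that $\norm{\vu_i-\va_i}\le\delta$ for all $i$. When $K$ is proportional to $m$ this is not enough for decoding, since $\norm{\mU-\mA}$ may be large. We first control the spectral norm and then remove the remaining error. Both steps use the identity $\E[\vb\sgn x_i]=\E|x_i|\,\va_i$, where $\E|x_i|\ge p$, and the bound
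\begin{equation}\label{eq:CS}
\norm{\E[\vb F]}^2\le2B^2\,\E F^2
\end{equation}
for scalar random variables $F$, which follows from $\E\ip{\vb}{\vw}^2\le2B^2\norm{\vw}^2$.

\emph{Step 1: the spectral norm.} Let $\mU^+$ have columns $\vu_i^+$. Put $z_i=\ip{\vb}{\vu_i}$ and $f_i=h(z_i)-\sgn x_i$. As before,
\[
\PP_\pm(|z_i-x_i|>1/3)\le\pi_0:=2e^{-c/\delta^2}.
\]
Fix the magnitudes and a unit vector $\vy\in\R^n$, and let $F=\sum_iy_if_i$. This is an odd function of the signs, so it has mean zero. The Poincar\'e inequality on the cube gives $\E_\pm F^2\le\sum_j\E_\pm(D_jF)^2$. Here $D_jF$ is half the difference between $F$ and its value when the sign of $x_j$ is reversed.

Let $\bs G=\diag(\vx)\mA^\top\mU$. Its norm and the magnitudes of its entries do not depend on the signs. We have $\norm{\bs G}\le C\norm{\mU}$, and each column of $\bs G$ has norm at most $C$. Let $\chi_{ij}$ indicate that $|z_i-x_i|>1/3$ either before or after reversing the sign of $x_j$. Then
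\[
|D_jf_i-G_{ji}h'(z_i)|\le CG_{ji}^2\chi_{ij}.
\]
Indeed, the left side vanishes when $\chi_{ij}=0$, by~\eqref{eq:h}, and also when $j\notin S$. Otherwise use Taylor's theorem if $j\ne i$, and $1/2\le|G_{ii}|\le B$ if $j=i$. Applying the Cauchy--Schwarz inequality along each row of $\bs G$, we obtain
\[
\sum_j(D_jF)^2\le C\norm{\bs G}^2\sum_iy_i^2\Bigl(h'(z_i)^2+\sum_jG_{ji}^2\chi_{ij}\Bigr).
\]
Hence $\E F^2\le C\pi_0\norm{\mU}^2$, and~\eqref{eq:CS} gives $\norm{\E[\vb\vf^\top]}\le C\sqrt{\pi_0}\,\norm{\mU}$.

It follows that $\mU^+$ is obtained by normalizing the columns of $\mA+\bs\Delta$, where
\[
\norm{\bs\Delta}\le\bigl(C\sqrt{\pi_0}\,\norm{\mU}+\sqrt n\,\nu\bigr)/p.
\]
By~\eqref{eq:CS} with $F=f_i$, each column of $\bs\Delta$ has norm at most $(C\sqrt{\pi_0}+\nu)/p\le\delta/2$. So $\norm{\vu_i^+-\va_i}\le\delta$, and the step can be repeated. Using~\eqref{eq:global} and~\eqref{eq:negl},
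\[
\norm{\mU^+-\mA}\le2(1+\norm{\mA})\norm{\bs\Delta}\le\tfrac12\norm{\mU-\mA}+\tfrac14\delta .
\]
The initial error is at most $\delta\sqrt n$. After $O(\log n)$ repetitions we therefore hold a matrix $\mU_0$ with $\norm{\mU_0-\mA}\le\delta$.

\emph{Step 2: arbitrary accuracy.} The convex set $\mathcal B=\{\mU:\norm{\mU-\mU_0}\le\delta\}$ contains $\mA$. Let $\mU\in\mathcal B$. Splitting into blocks shows that $\mA$ has RIC at most $3\delta$ at order $3K$, so $\mU$ has RIC at most $C\delta$ at that order (compare~\cite[Thm.~1]{HS}).

Let $H(t)=t\,h(t)^2$. This function is Lipschitz, vanishes for $|t|\le1/3$, and equals $t$ for $|t|\ge2/3$. We decode an observation by starting from $\vx^0=\bs0$ and setting
\[
\vy^t=\vx^t+\mU^\top(\hat{\vb}-\mU\vx^t),\qquad
\vx^{t+1}=\text{best $K$-term approximation to }H(\vy^t),
\]
where $H$ acts entrywise. For the analysis, let $\vx^\#$ be the least squares solution of $\mU\bs z=\vb$ among vectors supported on $S$. Put $\vy^\#=\vx^\#+\mU^\top(\vb-\mU\vx^\#)$, which agrees with $\vx^\#$ on $S$. Then
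\[
\vy^t-\vy^\#=(\bs I-\mU^\top\mU)(\vx^t-\vx^\#)+\mU^\top\ve.
\]
With $\Omega=S\cup\supp\vx^{t+1}$, the definition of $\vx^{t+1}$ and the RIC of $\mU$ give
\[
\norm{\vx^{t+1}-\vx^\#}\le2\norm{H(\vy^t)_\Omega-\vx^\#}
\le2\norm{H(\vy^\#)-\vx^\#}+C\delta\norm{\vx^t-\vx^\#}+C\norm{\ve}.
\]
After $O(\log(n/\nu))$ iterations, the output $\hat{\vx}$ obeys $\norm{\hat{\vx}-\vx^\#}\le4\norm{H(\vy^\#)-\vx^\#}+\nu$.

Let $\vd=\vy^\#-\vx$. If $|d_j|\le1/3$, then $H(y_j^\#)=x_j^\#$ and $h(x_j^\#)=\sgn x_j$. Otherwise each of these equalities fails by at most $C|d_j|$. Hence $\vf=h(\hat{\vx})-\sgn\vx$ satisfies
\[
\norm{\vf}^2\le C\sum_jd_j^2\,\mathbf 1\{|d_j|>1/3\}+C\nu^2 .
\]
The point of using $\vx^\#$ is that $\vd$ is linear in the signs. Precisely, $\vd=\bs Q(\mA-\mU)\vx$, where the rows of $\bs Q$ indexed by $S$ form the pseudoinverse $\mU_S^\dagger$, and the remaining rows are those of $\mU^\top(\bs I-\mU_S\mU_S^\dagger)$. Every row has norm at most $2$, and $\norm{\bs Q}^2\le C/p$. So the variances $s_j^2=\E_\pm d_j^2$ obey
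\[
s_j\le C\delta,\qquad\sum_js_j^2\le Cp^{-1}\norm{\mU-\mA}_F^2.
\]
Since $\E_\pm d_j^4\le3s_j^4$, the Cauchy--Schwarz inequality bounds the mean of $d_j^2\,\mathbf 1\{|d_j|>1/3\}$ by $Cs_j^2e^{-c/\delta^2}$. Therefore
\[
\E\norm{\vf}^2\le Cp^{-1}e^{-c/\delta^2}\norm{\mU-\mA}_F^2+C\nu^2 .
\]

Now estimate $\E[\hat{\vb}\,h(\hat{\vx})^\top]$ from fresh observations. Its entries are means of polynomially bounded variables, so we may assume that the estimate is within $\nu$ in Frobenius norm of
\[
\E[\vb\,h(\hat{\vx})^\top]=\mA\diag(\E|x_i|)+\E[\vb\vf^\top].
\]
Normalize its columns and project the result onto $\mathcal B$ in the Frobenius norm, calling the outcome $\mU'$. The projection does not increase the distance to $\mA$. Applying~\eqref{eq:CS} to each column and then using~\eqref{eq:negl}, we get
\[
\norm{\mU'-\mA}_F\le Cp^{-1}\bigl((\E\norm{\vf}^2)^{1/2}+\nu\bigr)\le\tfrac12\norm{\mU-\mA}_F+\tfrac14\eps .
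\]
After $O(\log(n/\eps))$ rounds the error is at most $\eps$. \hfill$\blacksquare$

%=================================================================
\section{Basis Pursuit with the Learned Matrix}\label{sec:BP}
%=================================================================
We return to the setting of~\cite{HS}. Let $\hat{\mA}$ be given by Theorem~\ref{thm:main}(ii) with $\eps\le1/10$, and label the coordinates so that $\bs\Pi=\bs I$. The observations cannot reveal this labeling, but any nominal matrix whose columns lie within $1/2$ of the true ones does. For small $c_0$, the RIC of $\hat{\mA}$ at order $2K$ is at most $1/4$.

Now let $\vx$ be \emph{any} vector with $\norm{\vx}\le\rho$. It need not be random or sparse. Suppose that $\hat{\vb}=\mA\vx+\ve$ with $\norm{\ve}\le\eps'$, and solve
\[
\bs z^\star=\argmin_{\bs z}\norm{\bs z}_1\quad\text{s.t.}\quad\norm{\hat{\mA}\bs z-\hat{\vb}}\le\eps'+\eps\rho .
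\]
The vector $\vx$ is feasible. Cand\`es' theorem~\cite[Thm.~1.2]{Candes}, which requires an RIC below $\sqrt2-1$, then gives
\begin{equation}\label{eq:BP}
\norm{\bs z^\star-\vx}\le C_0K^{-1/2}\norm{\vx-\vx_K}_1+C_1(\eps'+\eps\rho).
\end{equation}
Here $\vx_K$ is the best $K$-term approximation to $\vx$, and $C_0,C_1$ are absolute constants.

A decoder that knows $\mA$ obtains~\eqref{eq:BP} without the term $\eps\rho$. This term is the multiplicative noise of~\cite{HS}, where its size is dictated by the error in the decoder's matrix. Here $\eps$ is chosen by the user, at a cost in observations and time which is polynomial in $1/\eps$, provided that the training observations are correspondingly clean.

%=================================================================
\section{Conclusion}\label{sec:concl}
%=================================================================
We showed that a matrix with a small RIC can be learned in polynomial time from observations of unknown sparse signals, with no assumption on how their supports are correlated. The sparsity can be proportional to $m$ when $n=O(m)$, and $m^{1-\alpha}$ when $n$ is polynomial in $m$. Once the matrix has been learned, BP has the usual guarantee for all signals, up to a term that can be made arbitrarily small.

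The exponent $C_*$ is very large, so the algorithm is not a practical one. The range~\eqref{eq:range} loses a factor $(n/m)^\alpha$, where CS with a known matrix loses only a logarithm, and we do not know whether polynomial time is possible in between. The proofs also use real, symmetric entries which are bounded and bounded away from zero.

%=================================================================
\appendix[Different cases of the law $\mu$]
%=================================================================
\subsection{Gaussian entries}
Some restriction on $\mu$ is unavoidable when the supports are arbitrary. If $S$ is a fixed set and the entries are Gaussian, then $\mA_S$ and $\mA_S\bs O$ give identically distributed observations for every orthogonal matrix $\bs O$.

\subsection{Two-valued entries}
Let $B=1$ and $m=n=4$, and let $S$ be a uniformly random pair. Then $\vx$ is uniform on the $24$ vectors with two zeros and two entries $\pm1$. A normalized Hadamard matrix permutes these vectors, so it cannot be distinguished from the identity. (An obstruction of this kind appears in~\cite{AV}.) Here every support meets a set of four indices in exactly two points. Excluding such sets of four indices is enough.

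\begin{prop}
Theorem~\ref{thm:main} also holds for $B=1$, provided that
\begin{equation}\label{eq:quad}
\PP\bigl(|S\cap T|\notin\{0,2\}\bigr)\ge p\qquad\text{for every set $T$ of four indices.}
\end{equation}
In particular, it holds if every three indices lie together in $S$ with probability at least $p$.
\end{prop}

\begin{proof}
Add a third condition to the test of Section~\ref{sec:select}: the estimate of $\E[\vb\,h(z)]$ must have norm at most $1.1$ times the estimate of $\E|h(z)|$. If $\vu$ is within $\delta$ of a frequent column $\va_i$, both quantities are within $p/100$ of $p_i$, by~\eqref{eq:CS} and~\eqref{eq:negl}. So such a vector is still accepted. The hypothesis $B>1$ was used only to show that an accepted vector has $\max_j|v_j|\ge1-\theta$. Suppose that this fails.

Let $T=\{j:|v_j|\ge1/2-\theta\}$. The Gram matrix of any five columns has norm at most $1+4\delta$, so $|T|\le4$. A small support misses $T$, and by Lemma~\ref{lem:rigid}(b) a regular support meets $T$ in exactly two points. Bad supports have probability less than $p$ by~\eqref{eq:irreg}. Thus~\eqref{eq:quad} forces $|T|\le3$. Put
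\[
\vg=\sum_{j\in T}\sgn(v_j)\,\va_j,\qquad X=\sum_{j\in T}\sgn(v_j)\,x_j .
\]
Then $\norm{\vg}\le1.74$, and $\ip{\vb}{\vg}-X$ has conditional variance at most $9\delta^2$.

On a regular support, $X/2$ is $0$ with probability $1/2$ and $\pm1$ otherwise, while $z-X/2$ has variance at most $\theta^2$. So $h(z)=X/2$ except with probability $9\theta^2$, and
\[
\E[\ip{\vb}{\vg}h(z)\mid S]\ge1-36\theta^2-3\delta\ge1.99\bigl(\tfrac12+9\theta^2\bigr)\ge1.99\,\E\bigl[|h(z)|\mid S\bigr].
\]
By~\eqref{eq:irreg}, the other supports contribute at most $C\omega p$ to $\E|h(z)|$. They contribute at most $C\omega p$ to $\E|\ip{\vb}{\vg}h(z)|$ as well, since the event $|\ip{\vb}{\vg}|>4$ accounts for at most $Ce^{-c/\delta^2}$. As $\E|h(z)|\ge p/3$, we conclude that
\[
\norm{\E[\vb\,h(z)]}\ge\frac{1.98}{1.74}\,\E|h(z)|>1.13\,\E|h(z)| .
\]
This contradicts the third condition.
\end{proof}

\end{document}
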